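\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\bC}{\mathbb C}\newcommand{\bR}{\mathbb R}\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}\newcommand{\bA}{\mathbb A}\newcommand{\bP}{\mathbb P}
\newcommand{\bT}{\mathbb T}\newcommand{\cC}{\mathcal C}\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}\newcommand{\cM}{\mathcal M}\newcommand{\cV}{\mathcal V}
\newcommand{\tM}{\widetilde M}\newcommand{\tN}{\widetilde N}
\newcommand{\hG}{\widehat\Gamma}\newcommand{\sJ}{\mathsf J}\newcommand{\ii}{\sqrt{-1}}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\Lie}{Lie}\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ev}{ev}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
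\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}

\title[Mirror symmetric Gamma conjecture for spherical Fano manifolds]{Mirror symmetric Gamma conjecture for spherical Fano manifolds via toric degeneration and Fourier transform}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a Fano manifold with a torus action that has an attractive fixed point, and suppose that $X$ has an equivariant toric degeneration. Every spherical Fano manifold is of this kind. From the degeneration we construct a Laurent polynomial with non-negative integer coefficients. We prove that its oscillatory integral over the positive real locus equals the equivariant quantum cohomology central charge of $\cO_X$. This establishes Iritani's mirror symmetric Gamma conjecture for $X$ as an exact identity. The proof uses no formula for the $J$-function or for the coefficients of the mirror.
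\end{abstract}

\maketitle

\section{Introduction}

The quantum differential equation of a Fano manifold $X$ of dimension $n$ is expected to be solved by oscillatory integrals. The mirror symmetric Gamma conjecture, as formulated by Iritani \cite[Section 3]{Ir23}, identifies the solution given by the positive real locus. It asks for Laurent polynomials $W_\tau$ with positive coefficients, depending on $\tau\in H^2(X;\bR)$, such that
\begin{equation}\label{eq:main}
\int_{\bR_{>0}^n}e^{-W_\tau/z}\,\frac{dx_1\cdots dx_n}{x_1\cdots x_n}
=\int_X\big(z^{c_1}z^{\deg/2}J_X(\tau,-z)\big)\cup\hG_X,\qquad z>0.
\end{equation}
Here $J_X$ is Givental's $J$-function and $\hG_X$ is the Gamma class. The right side is the quantum cohomology central charge of $\cO_X$.

Iritani proved \eqref{eq:main} for toric Fano manifolds and Fano complete intersections in them \cite{Ir09,Ir11}. Versions for other mirrors are due to Fang--Wang--Zhou \cite{FWZ} for del Pezzo surfaces and to Chow \cite{Chow} for flag varieties. Milanov has proposed an equivariant version for GKM manifolds \cite[Conjecture 1.5]{Mil}. Aleshkin--Fang--Wang \cite{AFW} showed that the toric case is the Fourier transform of Euler's integral for the Gamma function, read as the equivariant statement for an affine space. All of these proofs start from an explicit mirror.

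We show that a single equivariant affine chart can take the place of the affine space in \cite{AFW}. Let a torus $T$ act on $X$. A fixed point $o$ is \emph{attractive} if some cocharacter of $T$ has only positive weights on $T_oX$. Equivariant toric degenerations are defined in Section \ref{sec:toric}; they depend on a subgroup $\Lambda\subset\Pic(X)$ containing $K_X$.

\begin{theorem*}
Let $X$ be a Fano manifold with a $T$-action that has an attractive fixed point. Every equivariant toric degeneration of $X$ determines Laurent polynomials $W_\tau$ with positive coefficients for which \eqref{eq:main} and its $T$-equivariant version hold, for all $\tau\in\Lambda_\bR$.

In particular, the mirror symmetric Gamma conjecture holds for every spherical Fano manifold and all $\tau\in H^2(X;\bR)$.
\end{theorem*}

The precise statement is Theorem \ref{thm:main}. Besides toric and flag manifolds, it covers wonderful compactifications of adjoint groups, horospherical Fano manifolds such as odd symplectic Grassmannians, and symmetric Fano manifolds such as the Cayley Grassmannian. The identity then holds for every positive Laurent polynomial mirror of $X$ of the correct degree (Corollary \ref{cor:any}). By \cite[Section 4]{Ir23}, it also gives the Gamma conjecture for anticanonical Calabi--Yau hypersurfaces in $X$ and for the total space of $K_X$. We do not prove \eqref{eq:main} for all Fano manifolds with a toric degeneration, since the argument needs the attractive fixed point.

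The coefficients of $W_\tau$ count holomorphic discs near the boundary of the toric fibre. A gluing argument expresses the constant terms of $x^{k}e^{-W_\tau}$, for cocharacters $k$ of $T$, as Gromov--Witten invariants. It follows that the equivariant oscillatory integral satisfies the differential and difference equations of the $J$-function. So it has the form
\begin{equation}\label{eq:intro}
\sum_F\int_F a_F(\lambda)\,J_X|_F\;\hG_F\prod_\nu\Gamma(\nu).
\end{equation}
Here $F$ runs over the fixed components of a one-parameter subgroup, $\nu$ runs over the equivariant Chern roots of the normal bundle of $F$, and $a_F$ is periodic in the equivariant parameter $\lambda$. The conjecture says that we may take $a_F=1$.

We apply a Fourier (Mellin) transform along the anticanonical direction. The terms of \eqref{eq:intro} become residues, and positivity of $W_\tau$ bounds them for large $\Im\lambda$. At $o$, the bound makes $a_o$ constant, as in Wielandt's characterization of the Gamma function. At the other components the bound is stronger, and Carlson's theorem removes the remaining ambiguity.

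\begin{remark*}
Non-equivariant identities between quantum periods and constant terms were proved by Tonkonog \cite{Ton} for monotone Lagrangian tori and by Johnston \cite{Joh} for intrinsic mirrors. Counting discs through a toric degeneration goes back to \cite{NNU}. The difference equations come from the shift operators of \cite{BMO,Ir17}. Comparing leading terms at fixed points is also the strategy of \cite{Chow}. The cancellation of poles in Proposition \ref{prop:A}(a) was proved for GKM manifolds in \cite{Mil}. Playing such cancellations against growth bounds is modelled on the uniqueness of stable envelopes \cite{AO}.
\end{remark*}

\subsection{Outline}
Section \ref{sec:toric} sets up toric degenerations and central charges. Section \ref{sec:lg} constructs the mirror. Section \ref{sec:fourier} proves the main theorem. Section \ref{sec:cycles} treats line bundles and other mirrors. The appendix contains a lemma on Laplace integrals.

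\section{Toric degenerations and central charges}\label{sec:toric}

We work over $\bC$. Throughout, $X$ is a Fano manifold of dimension $n\ge1$ with an action of a torus $T$, and $c_1=c_1(X)$.

\subsection{Section rings}
Fix a subgroup $\Lambda\subset\Pic(X)$ containing $K_X$. Fix a rational polyhedral cone $\Sigma\subset\Lambda_\bR$ that contains $-K_X$ in its interior and whose non-zero elements are ample. Put $G=\Hom(\Lambda,\bC^*)$ and
\[
C=\Spec\bigoplus_{L\in\Sigma\cap\Lambda}H^0(X,L),\qquad
C^\circ=\Spec_X\bigoplus_{L\in\Lambda}L .
\]
Then $C^\circ$ is a $G$-torsor over $X$ and is open in $C$. Sections of $L$ are functions of weight $L$.

Suppose a holomorphic germ $\varphi(t)$ in $C$ lies in $C^\circ$ for $t\neq0$ but not for $t=0$. Since $X$ is proper,
\begin{equation}\label{eq:basepoint}
\varphi(t)=t^\gamma\varphi^\circ(t),\qquad \varphi^\circ(0)\in C^\circ,\qquad 0\ne\gamma\in\Lambda^\vee .
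\end{equation}
Every $L\in\Sigma\cap\Lambda$ has a base point free multiple. Hence $\gamma\in\Sigma^\vee$, and $\langle c_1,\gamma\rangle\ge1$.

We lift the action of $T$ to $C^\circ$, which linearizes every $L\in\Lambda$. After passing to a finite cover of $T$, we may assume that $K_X$ receives its canonical linearization.

\subsection{Degenerations}
\begin{definition}
An \emph{equivariant toric degeneration} of $X$ is a flat affine morphism of finite type $\cC\to B$ to a smooth connected pointed curve $(B,0)$, with a fibrewise action of $G\times T$ and with $\cC/\!/G=B$, such that:
\begin{itemize}
\item over $B\setminus0$ it is the family of varieties $C_s$ attached as above to a smooth projective $T$-equivariant family of Fano manifolds $X_s$, one of which is $X$;
\item $C_0$ is a normal affine toric variety, on which $G\times T$ acts through the open torus $\bT$.
\end{itemize}
\end{definition}

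\begin{example}\label{ex:spherical}
Let $X$ be spherical under a connected reductive group with maximal torus $T$, and take $\Lambda=\Pic(X)$. Then $C$ is an affine spherical variety. By Alexeev--Brion \cite[Section 2]{AB}, an affine spherical variety has a flat degeneration over $\bA^1$ to a normal affine toric variety, trivial away from $0$ and equivariant for the maximal torus. Also $X^T$ is finite, so a general cocharacter has an attractive fixed point.
\end{example}

Fix a degeneration. Write $C_0=\Spec\bC[\sigma^\vee\cap\tM]$ and let $\tN$ be the lattice dual to $\tM$. There are dual exact sequences
\[
0\to M\to\tM\to\Lambda\to0,\qquad 0\to\Lambda^\vee\to\tN\to N\to0,
\]
with $M$ and $N$ of rank $n$. We use the same letter for a cocharacter of $G\times T$ and for its image in $\tN$. Let $\Delta\subset\sigma^\vee$ be the polytope lying over $-K_X$.

Part (a) of the next lemma is a standard use of reciprocity; compare \cite{Ste}.

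\begin{lemma}\label{lem:rho}
\begin{enumerate}
\item[(a)] The polytope $\Delta$ has a unique interior lattice point $\rho$. It has $T$-weight zero, and it lies at lattice distance one from each facet of the cone over $\Delta$.
\item[(b)] Put $\cV=\{v\in\sigma\cap\tN:\langle\rho,v\rangle=1\}$, and let $P\subset N_\bR$ be the polytope dual to $\Delta-\rho$. The finite set $\cV$ maps into $P$, and its image contains all vertices of $P$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By flatness, the generating function of the lattice points in the cone over $\Delta$ is
\[
\mathsf h(y,a)=\sum_{j\ge0}\operatorname{tr}\big(a\,|\,H^0(X,-jK_X)\big)\,y^j,\qquad a\in T.
\]
Kodaira vanishing and Serre duality give $(-1)^{n+1}\mathsf h(y^{-1},a^{-1})=y\,\mathsf h(y,a)$. By Stanley reciprocity, the left side is the generating function of the interior lattice points. So there is one interior point $\rho$ of degree one, and it has weight zero. By counting, every interior lattice point is $\rho$ plus a lattice point of the cone. This gives the claim on facets.

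(b) Since $\rho$ is interior to $\sigma^\vee$, the set $\cV$ is finite. It maps into $P$ by definition. After shrinking $B$, lift the character $\rho$ to a function $f$ on $\cC$ of the same $G\times T$-weight. On each $X_s$, it is a $T$-invariant anticanonical section.

Let $G'\subset G$ be the kernel of the character $K_X$, and let $\cC'=\cC/\!/G'$ be the family of anticanonical cones. A vertex of $P$ gives a toric divisor of $C_0'$. At a general point of this divisor, $\cC'\to B$ is smooth, and $f$ is part of a system of coordinates by (a). Choose a germ $\varphi'_s(t)\in C'_s$ at this point with $f(\varphi_s'(t))=t$.

Away from $(t,s)=(0,0)$, the map $\cC\to\cC'$ pulls back to a $G'$-torsor. This torsor is trivial, because the punctured bidisc is simply connected and the associated line bundles extend coherently. By Hartogs' theorem, a section extends to a germ $\varphi_s(t)\in C_s$. Then $\varphi_0$ is $t^v$ times a germ in $\bT$, where $v\in\cV$ lies over the given vertex.
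\end{proof}

We keep the function $f$. The locus $f\ne0$ in $C_0$ is $\bT$, and in $C_s$ it is contained in $C_s^\circ$.

\subsection{Central charges}
For $\tau\in\Lambda_\bC$, viewed as an equivariant class, the equivariant $J$-function is
\[
J(\tau,z)=e^{\tau/z}\Big(1+\sum_{\beta\ne0}e^{\langle\tau,\beta\rangle}\,
\ev_*\frac{[\overline M_{0,1}(X,\beta)]^{\rm vir}}{z(z-\psi)}\Big).
\]
The equivariant Gamma class $\hG_X$ is the product of $\Gamma(1+\nu)$ over the equivariant Chern roots $\nu$ of $TX$. For $L\in\Lambda$ and $\lambda\in\Lie T$ near $0$, set
\begin{equation}\label{eq:Z}
Z(L)(\tau,\lambda)=\int_X J(\tau,-1)\,\hG_X\,e^{2\pi\ii\,c_1^T(L)}
=Z(\cO_X)(\tau-2\pi\ii L,\lambda).
\end{equation}
The variable $z$ is restored by evaluating at $(\tau-c_1\log z,\lambda/z)$. By homogeneity of $J$, this gives the right side of \eqref{eq:main} when $L=\cO_X$ and $\lambda=0$. These functions are the same for all $X_s$ with $s\neq0$.

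\section{Mirror Landau--Ginzburg model}\label{sec:lg}

\subsection{Discs near the toric boundary}
After shrinking $B$, choose homogeneous generators $f=y_0,y_1,\dots,y_r$ of $\cO(\cC)$ over $\cO(B)$ that restrict to characters $\rho=m_0,m_1,\dots,m_r$ on $C_0$. By Lemma \ref{lem:rho}(b), $\rho$ is primitive. So the surjection $\bZ^{r+1}\to\tM$, $e_i\mapsto m_i$, has a splitting that sends $\rho$ to $e_0$. This splitting defines a $G\times T$-equivariant map
\[
\pi:\{y_0\cdots y_r\ne0\}\to\bT,\qquad \pi|_\bT=\mathrm{id},\qquad \rho\circ\pi=f .
\]
The map $(\pi,s)$ is \'etale along $\bT$. Hence, on any compact subset of $\bT$ and for small $s$, $\pi$ has a local inverse $\iota_s$ with values in $C_s$ and close to the identity.

By a \emph{disc} we mean a holomorphic map of Sobolev class $W^{2,2}$ on the unit disc. Discs in a complex manifold form a complex Hilbert manifold \cite{For}. Boundary values of $\Lie\bT$-valued functions split as $H_+\oplus H_-$, according to non-negative and negative Fourier modes.

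A rational curve through a general point of a Fano manifold has anticanonical degree at least two. So the curves of degree one sweep out a proper closed subset of each $X_s$. Let $\Xi\subsetneq\bT$ be the limit as $s\to0$ of its preimage in $C_s^\circ$.

Fix $v\in\cV$, a disc $b$ in $\bT$ with $b(0)\notin\Xi$, and a small $\eta>0$. For small $s\ne0$, let $\cD_s(v,b)$ be the set of discs $\varphi$ in $C_s^\circ$ whose boundary values are
\begin{equation}\label{eq:bv}
\iota_s\big(t^v\,b\,e^{u+p}\big),\qquad u\in H_+,\quad p\in H_-,\quad \|u\|,\|p\|<\eta,\quad\langle\rho,p\rangle=0 .
\end{equation}
The function $f\circ\varphi$ has exactly one zero, and the last condition says that this zero is $t=0$. Thus $\cD_s(v,b)$ is a manifold. Its tangent space consists of the sections of $\varphi^*TC_s^\circ$ that are tangent to $\{f=0\}$ at $t=0$. The differential of $\varphi\mapsto u$ is a Toeplitz operator with invertible symbol, so this map is Fredholm.

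\begin{lemma}\label{lem:proper}
As $s\to0$, $\|p\|\to0$ uniformly on $\cD_s(v,b)$. For small $s\ne0$, the functions $p$ form a precompact set, and the map $u:\cD_s(v,b)\to\{\|u\|<\eta\}$ is proper.
\end{lemma}

\begin{proof}
The discs are uniformly bounded by the maximum principle, and $|f\circ\varphi|\ge c|t|$ for some $c>0$. So for small $s$, the annulus $1/3\le|t|\le1$ is mapped close to a fixed compact subset of $\bT$. We may therefore compute $p$ as the negative Laurent part of $\log(\pi(\varphi)/t^vb)$ on $|t|=1/2$. This gives precompactness.

A locally uniform limit of such discs as $s\to0$ maps the punctured disc to $\bT$. It is therefore $t^v$ times a holomorphic map to $\bT$, and its negative part vanishes. This proves the first claim.

Now fix $s$, and suppose $u(\varphi_j)$ converges. A subsequence of $\varphi_j$ converges to a disc $\varphi$ in $C_s$, and we must show $\varphi(0)\in C_s^\circ$. If not, write $\varphi=t^\gamma\varphi^\circ$ as in \eqref{eq:basepoint}. Since $f\circ\varphi$ has a simple zero, $\langle c_1,\gamma\rangle=1$ and $|f\circ\varphi^\circ|\ge c$. So the whole disc $\varphi^\circ$ lies near $\bT$. This forces $v=\gamma$, $p=0$ and $\pi(\varphi^\circ(0))=b(0)e^{u(0)}$.

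On the other hand, by Gromov compactness the images of $\varphi_j$ in $X_s$ bubble off a rational curve of anticanonical degree one through the image of $\varphi^\circ(0)$. For small $\eta$ and $s$, this contradicts $b(0)\notin\Xi$.
\end{proof}

The fibres of $u$ are compact analytic subsets of a Hilbert space, hence finite. So every component of $\cD_s(v,b)$ has index at most zero. We use the degree of a proper holomorphic Fredholm map of index zero \cite{ET}. It is homotopy invariant, and each point of a fibre counts positively.

\begin{definition}
Let $c_v\in\bZ_{\ge0}$ be the degree of $u$ on the components of $\cD_s(v,b)$ of index zero. The \emph{superpotential} is
\[
W=\sum_{v\in\cV}c_v\,x^v\in\bC[\tN].
\]
\end{definition}

The number $c_v$ does not depend on $s$, $\eta$ or $b$, because the admissible discs $b$ form a connected set.

For $\tau\in\Lambda_\bC$, let $Y_\tau\subset\Spec\bC[\tN]$ be defined by $x^\gamma=e^{\langle\tau,\gamma\rangle}$ for all $\gamma\in\Lambda^\vee$. It is a torsor under $\Spec\bC[N]$ and carries the standard invariant form $\Omega$. Put $W_\tau=W|_{Y_\tau}$, and write $\CT$ for the constant term on $Y_\tau$. In the coordinates $x^v=e^{\langle\xi,v\rangle}$, the positive locus for real $\tau$ is
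\[
Y_\tau^+=\{\xi\in\tM_\bR:\xi\mapsto\tau\}.
\]

\begin{lemma}\label{lem:newton}
For real $\tau$, the Newton polytope of $W_\tau$ is $P$.
\end{lemma}

\begin{proof}
After rescaling $t$, the germs $\varphi_s$ from the proof of Lemma \ref{lem:rho}(b) lie in some $\cD_s(v,b)$. We can arrange $b(0)\notin\Xi$ by choosing the point of the divisor and the rescaling generally. It remains to see that their index is zero.

Up to sign, the index is the winding number of the invariant volume form of $\bT$ along the boundary, relative to a generator of $\varphi_s^*K_{C_s^\circ}(\log f)$. The $G'$-directions contribute nothing, so we may compute it on $\cC'$. There the family of discs extends to $s=0$ inside the smooth locus, and at $s=0$ the invariant form is itself a generator. So the index is zero and $c_v>0$.
\end{proof}

\subsection{Curves with prescribed asymptotics}\label{sec:curves}
Let $\beta$ be a cocharacter of $G\times T$ and put $d=\langle\rho,\beta\rangle$. For $y\in C_s$ near $\bT$, let $\mathcal Q_\beta(y)$ be the space of polynomial maps $\varphi:\bA^1\to C_s$ with
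\[
t^{-\beta}\varphi(t)\to y\qquad(t\to\infty).
\]
It is empty unless $\beta\in\sigma$. Let $\mathcal Q^\circ_\beta(y)$ be the open subset of maps with values in $C_s^\circ$. The polynomial $f(\varphi(t))/f(y)$ is monic of degree $d$. This defines a map
\[
\zeta:\mathcal Q_\beta(y)\to\bA^d .
\]
Rescaling $t$ gives positive gradings on the coordinate rings of both sides. For $s=0$, the only point over $t^d$ is $t^\beta y$. By the graded Nakayama lemma, $\zeta$ is finite, in the family, for all $y$ near a given point of $\bT$.

An element of $\mathcal Q^\circ_\beta(y)$ is a section of the $X_s$-bundle over $\bP^1$ with transition function $t^\beta$. Its normal bundle has degree $d$, because $f$ is an invariant anticanonical section. Sections through a general point are free. So for general $y$, the space $\mathcal Q^\circ_\beta(y)$ is smooth of dimension $d$. Let $n_\beta$ be the degree of $\zeta$ on it.

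\begin{proposition}\label{prop:count}
The number $n_\beta$ is the coefficient of $x^\beta$ in $W^d$.
\end{proposition}

\begin{proof}
Choose general $y\in\bT$ and $g=\prod_{i=1}^d(t-a_i)$. For small $s\ne0$, the fibre of $\mathcal Q^\circ_\beta(\iota_s(y))$ over $g$ consists of $n_\beta$ reduced points. Since $\zeta$ is finite, each of them is close to a point of the fibre for $s=0$. The latter points are the maps
\[
\varphi_0(t)=\prod_i(t-a_i)^{v_i}\,y,\qquad v_i\in\cV,\quad \sum_i v_i=\beta .
\]
We show that exactly $\prod_ic_{v_i}$ points are close to $\varphi_0$.

Take disjoint small discs $D_i$ centred at $a_i$, and identify each with the unit disc. Write $\varphi_0|_{D_i}=t^{v_i}b_i$. Since $y$ is general, $b_i(0)\notin\Xi$. Given $(\varphi_i)\in\prod_i\cD_s(v_i,b_i)$, the function $p_i$ extends holomorphically to the complement of $D_i$ and vanishes at $\infty$. Consider the Fredholm maps
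\[
\Psi_\theta\big((\varphi_i)_i\big)=\Big(u_i-\theta\sum_{j\ne i}p_j|_{D_i}\Big)_i,\qquad 0\le\theta\le1 .
\]
At a zero of $\Psi_1$, the discs $\varphi_i$ glue to the map $t^\beta\iota_s\big(t^{-\beta}\varphi_0\,e^{\sum p_j}\big)$ on the complement of $\bigcup D_i$. The result is a point $\varphi$ of the fibre close to $\varphi_0$. Conversely, for such a point the function $\log(\pi(\varphi)/\varphi_0)$ is holomorphic outside $\bigcup D_i$ and vanishes at $\infty$. So it is the sum of its negative parts $p_j$, and $\varphi$ comes from a zero of $\Psi_1$.

Extend $\varphi^*TC_s^\circ$ to $\bP^1$ using $t^\beta$; this bundle has degree $d$. Let $\mathcal F$ be the subsheaf of sections that vanish at $\infty$ and are tangent to $\{f=0\}$ at each $a_i$. By Mayer--Vietoris, the kernel and cokernel of $d\Psi_1$ are $H^0(\mathcal F)$ and $H^1(\mathcal F)$. We have $H^0(\mathcal F)=\ker d\zeta=0$ and $\chi(\mathcal F)=0$. So every zero of $\Psi_1$ is regular of index zero. Since each factor has index at most zero, each has index zero.

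By Lemma \ref{lem:proper}, the zeros of the homotopy $\Psi_\theta$ form a compact set. The number of zeros of $\Psi_1$ is therefore the degree of $\Psi_0$, which is $\prod_ic_{v_i}$.
\end{proof}

\section{Oscillatory integrals and Fourier transform}\label{sec:fourier}

Assume from now on that $X$ has an attractive fixed point $o$. Fix $\tau\in\Lambda_\bR$ and a cocharacter $k$ of $T$ with positive weights on $T_oX$. Replacing $k$ by a multiple, we assume that its image in $N$ lies in the lattice generated by the exponents of $W_\tau$. Until the end of the proof of Theorem \ref{thm:main}, we work equivariantly for this $\bC^*$, with parameter $\lambda\in\bC$. We compare
\[
I(\lambda,Q)=\int_{Y_\tau^+}e^{-QW}x^{\lambda k}\,\Omega
\qquad\text{and}\qquad
Z(\lambda,Q)=Z(\cO_X)(\tau+c_1\log Q,\lambda k).
\]
By Lemma \ref{lem:newton}, $I$ converges for $\Re Q>0$ and is entire in $\lambda$.

\subsection{The A-model}
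Let $F$ be a fixed component. Each equivariant Chern root $\nu$ of its normal bundle equals $w\lambda$ plus a nilpotent class, with $w\in\bZ\setminus0$. Let $\mu_F$ be the sum of these weights. Since $-K_X$ is ample, the largest value $\mu_+$ of $\mu_F$ is attained only at $o$. Let $\mu_-$ be the smallest value. A component with $\mu_-<\mu_F<\mu_+$ has weights of both signs.

A homogeneous section of $-jK_X$ that does not vanish on $F$ is a function on $C$ of $k$-weight $-j\mu_F$. Hence
\begin{equation}\label{eq:interval}
\langle\Delta,k\rangle=[-\mu_+,-\mu_-],\qquad\text{and}\qquad \mu_-<0<\mu_+ .
\end{equation}

Let $\mathbb J(\tau,z)$ be the matrix extension of $J$, so that $\mathbb J\,1=J$ and $z\partial_D\mathbb J=\mathbb J\circ(D\star)$ for divisor classes $D$. For $\alpha\in H^{\rm even}_{\bC^*}(X)$, define
\[
\sJ(\alpha)=(\sJ_F(\alpha))_F,\qquad
\sJ_F(\alpha)=\big(\mathbb J(\tau+c_1\log Q,-1)\alpha\big)\big|_F\;\hG_F\prod_\nu\Gamma(\nu).
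\]
By localization, $Z=\sum_F\int_F\sJ_F(1)$.

Since $X$ is Fano, the differential equation in $Q$ has polynomial coefficients. It is Fuchsian at $Q=0$, with exponents $-\mu_F\lambda$. So $\sJ$ is an invertible matrix of functions that are holomorphic in $\log Q$ and meromorphic in $\lambda$, with poles in a discrete subset of $\bQ$.

Let $\cM$ be the $\bC[\lambda,Q^{\pm1}]$-span of the $\sJ(\alpha)$, and let $S$ be the shift $\lambda\mapsto\lambda+1$. Then
\begin{equation}\label{eq:shift}
\cM\text{ is stable under }Q\partial_Q\text{ and }S^{\pm1}.
\end{equation}
For $S^{\pm1}$ this is \cite[Theorem 3.14]{Ir17}; see also \cite{BMO}. That theorem says that $\mathbb J$ intertwines the Seidel shift operator with the operator acting on $F$ as $S$ followed by multiplication by $\prod_\nu\Gamma(\nu+w)/\Gamma(\nu)$. The Seidel shift operator is polynomial in $\lambda$, and it is a Laurent polynomial in $Q$ because $X$ is Fano.

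Define a $\bC[Q^{\pm1}]$-linear map $\mathsf G$ on $\cM$ by letting $\mathsf G(\sJ(\alpha))$ be the $H^0(X)$-component of $\mathbb J\alpha$ at $\lambda=0$. It commutes with $Q\partial_Q$ and vanishes on $\lambda\cM$.

\begin{proposition}\label{prop:A}
\begin{enumerate}
\item[(a)] The function $Z(\lambda,Q)$ is entire in $\lambda$.
\item[(b)] For all $j\in\bZ$, we have $\mathsf G(S^j\sJ(1))=\CT\big(x^{jk}e^{-QW}\big)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We absorb $c_1\log Q$ into $\tau$. Let $c=a/m$ be a rational number in lowest terms, with $m>0$. Consider the orbifold
\[
E_c=\big[(X\times(\bC^2\setminus0))/\bC^*\big],\qquad
\epsilon\cdot(x,t_0,t_1)=(k(\epsilon)^ax,\ \epsilon^mt_0,\ \epsilon t_1).
\]
A section of $E_c\to\bP(m,1)$ is a map $\phi:\bA^1\to X$ such that $k(t)^{-c}\phi(t)$ has a limit at $\infty$. This limit lies in the fixed locus $X^{(m)}$ of the $m$-th roots of unity.

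For $\gamma\in\Lambda^\vee_\bQ$, let $\mathcal Z_\gamma$ be the stack of genus zero twisted stable maps to $E_c$ in the section classes of degree $\gamma$, with no bubble over $\infty$. The degree is normalized so that a section lifts to $C^\circ$ with asymptotics $t^{ck+\gamma}$.

Let a second copy of $\bC^*$ rotate $t$, with equivariant parameter $z$. The subtorus $\lambda=cz$ acts trivially on $X^{(m)}$. Its fixed locus in $\mathcal Z_\gamma$ is proper, being open and closed in the fixed locus of the full moduli stack. So at $z=-1$, the localized pushforward under evaluation at $\infty$,
\[
\Phi_\gamma=\ev_*[\mathcal Z_\gamma]^{\rm vir},
\]
is a class on $X^{(m)}$ that is regular at $\lambda'=0$. Here $\lambda'=\lambda+c$ is the equivariant parameter on $X^{(m)}$.

Now apply virtual localization \cite{GP} for the two-dimensional torus. A fixed map is a constant section through some $F$, with a tree attached over $t=0$. The trees contribute $J(\tau,-1)|_F$. In the normal direction $\nu$, the deformation $t^i$ of the section has weight $\nu+i$. With the value at $\infty$ fixed, the deformations have $0\le i<cw$, and the obstructions have $cw\le i<0$. Their inverse Euler class is $\Gamma(\nu)/\Gamma(\nu+\lceil cw\rceil)$. Therefore
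\begin{equation}\label{eq:loc}
\sJ_F(1)=\Big(e^{-\tau}\sum_\gamma e^{\langle\tau,\gamma\rangle}\Phi_\gamma\Big)\Big|_F\;\hG_F\prod_\nu\Gamma\big(\nu+\lceil cw\rceil\big).
\end{equation}
On the right, $e^{-\tau}$ is taken with parameter $\lambda'$, which accounts for the degree of the constant section.

Put $\nu'=\nu+cw$; these are the Chern roots for the parameter $\lambda'$. Directions tangent to $X^{(m)}$ have $cw\in\bZ$ and contribute $\Gamma(1+\nu')/\nu'$. The other directions contribute $\Gamma(\nu'+\lceil cw\rceil-cw)$, where the shift lies in $(0,1)$ and depends only on $w$ modulo $m$. The factors $1/\nu'$ are the denominators of the localization formula on $X^{(m)}$. So for each $\gamma$, the sum over $F$ is the integral over $X^{(m)}$ of a class regular at $\lambda'=0$. The series in $\gamma$ converges uniformly on a small circle around $\lambda=-c$. Hence $Z$ has no pole at $-c$, which proves (a).

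For (b), take $c=-j$. By \eqref{eq:loc}, we must compute the restriction of $\Phi_\gamma$ to a general point of $X$ at $\lambda'=0$. We do this on $X_s$ with $s$ small, at the image of a general $y$. Put $\beta=ck+\gamma$ and $d=\langle\rho,\beta\rangle$.

Contracting trees to base points \cite{Giv} maps the fibre of $\mathcal Z_\gamma$ properly to $\mathcal Q_\beta(y)$. A stratum with trees of classes $\gamma_1,\dots,\gamma_l$ has image of dimension at most $d-\sum_i(\langle c_1,\gamma_i\rangle-1)$. If $\langle c_1,\gamma_i\rangle=1$, that tree can be attached at only finitely many points of the section, so the dimension drops further. Thus all strata with trees have image of dimension less than $d$.

It follows that the virtual class pushes forward to $n_\beta[\bA^d]$ under the finite map $\zeta$. The weights of $\bA^d$ are $-1,\dots,-d$, so the restriction of $\Phi_\gamma$ is $(-1)^dn_\beta/d!$. By Proposition \ref{prop:count}, this is the coefficient of $x^\beta$ in $e^{-W}$. Summing over $\gamma$ gives (b).
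\end{proof}

\subsection{The B-model}
Call a function \emph{admissible} if it has the form
\[
h(\lambda,Q)=\sum_F\int_Fa_F(\lambda)\,\sJ_F(1),
\]
where each $a_F$ is a $1$-periodic meromorphic function with values in $H^{\rm even}(F)$. Such a function has an expansion
\begin{equation}\label{eq:expansion}
h=\sum_{\mu}\sum_{d\ge0}\sum_{j=0}^nh_{\mu,d,j}(\lambda)\,Q^{d-\mu\lambda}(\log Q)^j,
\end{equation}
in which the terms with index $\mu$ come from the components with $\mu_F=\mu$.

\begin{proposition}\label{prop:B}
The oscillatory integral $I$ is admissible. It satisfies a non-zero linear differential equation in $Q$ with coefficients in $\bC[\lambda,Q]$.
\end{proposition}

\begin{proof}
Let $\mathcal A$ be the algebra generated by $\lambda$, $Q^{\pm1}$, $Q\partial_Q$ and $S^{\pm1}$. We first show that every $D\in\mathcal A$ with $D\sJ(1)=0$ satisfies $DI=0$. Write
\[
D(x^{\lambda k}e^{-QW})=\Theta(x,\lambda,Q)\,x^{\lambda k}e^{-QW},
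\]
where $\Theta$ is a polynomial in $\lambda$, $Q^{\pm1}$, $W$ and $x^{\pm k}$. Apply $\mathsf G\circ S^j$ to the equation $D\sJ(1)=0$. By Proposition \ref{prop:A}(b),
\[
\CT\big(\Theta(x,j,Q)\,x^{jk}e^{-QW}\big)=0\qquad\text{for all }j\in\bZ .
\]
By Lemma \ref{lem:laplace}(a), the Gaussian expansion of $\Theta x^{\lambda k}$ at the minimum $x_c$ of $W_\tau$ vanishes for all integers $\lambda$. Its coefficients are $x_c^{\lambda k}$ times polynomials in $\lambda$, so it vanishes for all $\lambda$. Lemma \ref{lem:laplace}(b) gives $DI=0$.

By \eqref{eq:shift}, the module $\mathcal A\,\sJ(1)$ has finite rank $e$ over $\bC[\lambda,Q^{\pm1}]$. This yields the differential equation.

Choose $D_1=1,D_2,\dots,D_e\in\mathcal A$ so that the vectors $D_i\sJ(1)$ form a basis over $\bC(\lambda,Q)$. Since the matrix $\sJ$ is invertible, these vectors remain independent over meromorphic functions. So there are scalar components $\mathsf j_1,\dots,\mathsf j_e$ of $\sJ(1)$ for which the matrix $\mathsf B=(D_i\mathsf j_l)$ is invertible. The vector $(D_iI)_i$ satisfies the same first order equations in $Q\partial_Q$ and $S$ as the columns of $\mathsf B$. Hence $\mathsf B^{-1}(D_iI)_i$ is independent of $Q$ and periodic in $\lambda$. The first row expresses $I$ as a periodic combination of the $\mathsf j_l$.
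\end{proof}

\subsection{Fourier transform}
The next estimate is where the positivity of $W$ and the position of $\mu$ in $[\mu_-,\mu_+]$ interact.

\begin{proposition}\label{prop:decay}
Let $h$ be $I$ or $Z$, and fix $\mu,d,j$. For $\Re\lambda$ in a bounded interval and $|\Im\lambda|$ large,
\[
|h_{\mu,d,j}(\lambda)|\le C|\lambda|^{A}\exp\Big(-\big(\tfrac\pi2|\mu|+\kappa\big)|\Im\lambda|\Big)
\]
for some constants $C$, $A$ and $\kappa\ge0$. If $\mu_-<\mu<\mu_+$, we can take $\kappa>0$.
\end{proposition}

\begin{proof}
Put $y=\Im\lambda$. For $Z$, the coefficients of $e^{\tau}J(\tau,-1)|_F$ are rational in $\lambda$. Stirling's formula gives the decay rate $\frac\pi2\sum|w|$ on $F$. This exceeds $\frac\pi2|\mu_F|$ when weights of both signs occur.

For $I$, take the Fourier transform in $\log Q$:
\begin{equation}\label{eq:mellin}
\widehat I(\lambda,\varsigma)=\int_0^\infty I(\lambda,Q)\,Q^\varsigma\,\frac{dQ}Q
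=\Gamma(\varsigma)\int_{Y_\tau^+}W^{-\varsigma}x^{\lambda k}\,\Omega .
\end{equation}
It converges absolutely for $\Re\varsigma\ge\varsigma_0$, uniformly for bounded $\Re\lambda$. For general $\lambda$, the expansion \eqref{eq:expansion} continues it meromorphically in $\varsigma$. For $|y|\ge1$, its only possible pole within distance $1/2$ of $\mu\lambda-d$ is that point. The principal part there is
\[
\sum_j\frac{(-1)^j\,j!\;I_{\mu,d,j}(\lambda)}{(\varsigma-\mu\lambda+d)^{j+1}} .
\]

The differential equation of Proposition \ref{prop:B} becomes a recursion in $\varsigma$ with polynomial coefficients. Iterating it a fixed number of times expresses $\widehat I$ near $\mu\lambda-d$ through values with $\Re\varsigma\ge\varsigma_0$. The coefficients have a fixed polynomial denominator. For large $|y|$, this denominator is bounded below on some circle around $\mu\lambda-d$ of radius between $1/4$ and $1/2$. By Cauchy's formula, it suffices to bound $\widehat I(\lambda,\varsigma)$ when $\Re\varsigma\ge\varsigma_0$ is bounded and $|\Im\varsigma-\mu y|\le1/2$.

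In this range, \eqref{eq:mellin} gives $|\widehat I|\le C|\Gamma(\varsigma)|$. This is the estimate with $\kappa=0$.

To improve it, write $\widehat I$ as an integral over $(\log Q,\xi)$. Shift the contour by $\ii(a,\theta)$, where $(a,\theta)\in\bR\times M_\bR$ satisfies
\begin{equation}\label{eq:phase}
|a+\langle\theta,v\rangle|<\pi/2\qquad\text{for all }v\in\cV .
\end{equation}
The coefficients of $W$ are non-negative. So on the shifted contour, $\Re(QW)$ is at least a fixed positive multiple of its unshifted value. The shift is therefore allowed, and it gives
\[
|\widehat I(\lambda,\varsigma)|\le C\exp\big(-(a\mu+\langle\theta,k\rangle)\,y\big).
\]
The pair $(a,\theta)$ may be replaced by its negative. So it is enough to find one with $|a\mu+\langle\theta,k\rangle|>\pi|\mu|/2$.

For $\mu=0$, take $a=0$ and a small $\theta$ with $\langle\theta,k\rangle\ne0$. For any other $\mu\in(\mu_-,\mu_+)$, by \eqref{eq:interval} there are $m\in\Delta$ and $\epsilon'>0$ with $-\langle m,k\rangle/\mu>1+\epsilon'$. Take
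\[
\theta=\epsilon(\rho-m),\qquad a=\frac\pi2-\epsilon(1+\epsilon')
\]
with $\epsilon>0$ small. Since $\langle\rho-m,v\rangle\le1$ on $\cV$, condition \eqref{eq:phase} holds. Since $\langle\rho,k\rangle=0$, we have $a+\langle\theta,k\rangle/\mu>\pi/2$.
\end{proof}

\subsection{Comparison of the central charges}

\begin{lemma}\label{lem:top}
Let $h\ne0$ be admissible and entire in $\lambda$. Let $\mu$ be the largest index that occurs in \eqref{eq:expansion}.
\begin{enumerate}
\item[(a)] Each $h_{\mu,d,j}$ is holomorphic for $\Re\lambda>d+1$.
\item[(b)] Suppose that, for some $d$, $j$ and $\kappa>0$, we have $h_{\mu,d,j}(\lambda)\Gamma(\lambda)^{-\mu}=O(e^{-\kappa|\Im\lambda|})$ as $|\Im\lambda|\to\infty$ in every vertical strip. Then $h_{\mu,d,j}=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Take a small circle around a point $\lambda_0$ with $\Re\lambda_0>d+1$, avoiding all poles. The indices $\mu_F$ are integers. So, uniformly on the circle,
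\[
Q^{\mu\lambda}h=\sum_{d'\le d}\sum_jh_{\mu,d',j}(\lambda)\,Q^{d'}(\log Q)^j+O(Q^{d+1/2})\qquad(Q\to0^+).
\]
Multiply by $(\lambda-\lambda_0)^i$ with $i\ge0$, and integrate over the circle. The left side gives zero. Hence each coefficient on the right gives zero, and none has a pole at $\lambda_0$.

(b) Let $V=\bigoplus_{\mu_F=\mu}H^{\rm even}(F)\otimes\bC(\lambda)$. For $r=(r_F)\in V$, put
\[
\mathsf e(r)=\sum_F\int_Fa_F\,e^{-\tau}\,\hG_F\prod_\nu\Gamma(\nu)\;r_F .
\]
Then $h_{\mu,d,j}=\mathsf e(r)$ for some $r\in V$. We have $S\circ\mathsf e=\mathsf e\circ\widetilde S$, where $\widetilde S$ shifts $r_F$ and multiplies it by a constant times $\prod_\nu\Gamma(\nu+w)/\Gamma(\nu)$. This factor is rational in $\lambda$ and is $O(\lambda^\mu)$ at infinity. So $\lambda^{-\mu}\widetilde S$ preserves the lattice $V_0$ of elements regular at $\lambda=\infty$.

Let $V'$ be the $\bC(\lambda)$-span of the $\widetilde S^ir$ with $i\ge0$. Choose a basis $r_1,\dots,r_e$ of $V'\cap V_0$ over the local ring at $\infty$, and put
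\[
U(\lambda)=\Gamma(\lambda)^{-\mu}\big(\mathsf e(r_1),\dots,\mathsf e(r_e)\big).
\]
Each $\mathsf e(r_i)$ is a combination of shifts of $h_{\mu,d,j}$ with rational coefficients. By (a), $U$ is holomorphic on a half-plane $\Re\lambda\ge A$. By hypothesis, it decays exponentially in the strip $A\le\Re\lambda\le A+1$. It also satisfies $U(\lambda+1)=\mathsf R(\lambda)U(\lambda)$, where the rational matrix $\mathsf R$ is bounded on the half-plane once $A$ is large. Hence
\[
|U(\lambda)|\le C^{\Re\lambda}e^{-\kappa'|\Im\lambda|}\qquad(\Re\lambda\ge A)
\]
for some $C,\kappa'>0$. By Carlson's theorem, a bounded holomorphic function on a half-plane that decays exponentially along the boundary is zero. Applied to $C^{-\lambda}U$, this gives $U=0$. Since $r\in V'$, we get $h_{\mu,d,j}=0$.
\end{proof}

\begin{theorem}\label{thm:main}
Let $X$ be a Fano manifold with a $T$-action that has an attractive fixed point. Let $W$ be the superpotential of an equivariant toric degeneration of $X$. Then $Z(\cO_X)$ is entire in $\lambda\in\Lie T$. For all $\tau\in\Lambda_\bR$ and $z>0$,
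\[
\int_{Y_\tau^+}e^{-W/z}\,x^{\lambda/z}\,\Omega=Z(\cO_X)(\tau-c_1\log z,\ \lambda/z).
\]
Moreover, $\CT(e^{W_\tau/z})$ is the $H^0(X)$-component of the non-equivariant $J$-function $J_X(\tau,z)$. For a spherical Fano manifold, this applies with $\Lambda=\Pic(X)$.
\end{theorem}

\begin{proof}
Let $w_1,\dots,w_n>0$ be the weights of $k$ at $o$. By Proposition \ref{prop:B},
\[
I_{\mu_+,0,0}(\lambda)=a_o(\lambda)\,e^{-\tau|_o}\prod_i\Gamma(w_i\lambda)
\]
with $a_o$ periodic. Lemma \ref{lem:top}(a) shows that $a_o$ is holomorphic on a right half-plane, hence entire. Since $\sum w_i=\mu_+$, Proposition \ref{prop:decay} shows that $a_o$ has polynomial growth in vertical strips. So $a_o$ is a constant $a$.

Put $h=I-aZ$. It is admissible, it is entire by Proposition \ref{prop:A}(a), and it has no terms of index $\mu_+$. Suppose $h\ne0$, and let $\mu$ be its largest index. By Proposition \ref{prop:decay},
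\[
\big|h_{\mu,d,j}(\lambda)\,\Gamma(\lambda)^{-\mu}\big|\le
C|\lambda|^A\exp\Big(-\big(\tfrac\pi2(|\mu|-\mu)+\kappa\big)|\Im\lambda|\Big).
\]
The decay rate is positive, because either $\kappa>0$ or $\mu=\mu_-<0$. By Lemma \ref{lem:top}(b), all $h_{\mu,d,j}$ vanish. This contradiction shows $I=aZ$.

To find $a$, set $\lambda=0$ and let $Q\to0^+$. By Lemma \ref{lem:newton} and the definition of $Z$,
\begin{equation}\label{eq:volume}
I(0,Q)\sim\vol(\Delta)\,|\log Q|^n,\qquad Z(0,Q)\sim\frac{(-K_X)^n}{n!}\,|\log Q|^n .
\end{equation}
By flatness, both leading coefficients equal $\lim_{j\to\infty} h^0(X,-jK_X)/j^n$. So $a=1$.

Taking $Q=1/z$ gives the identity on the line $\bC k\subset\Lie T$. The cocharacters with positive weights on $T_oX$ are the lattice points of an open cone, so these lines are Zariski dense. The two sides therefore have the same Taylor series at $\lambda=0$, and the left side is entire.

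The statement on constant terms is Proposition \ref{prop:A}(b) with $j=0$. The last statement follows from Example \ref{ex:spherical}.
\end{proof}

\section{Mirror cycles and other mirrors}\label{sec:cycles}

We keep the hypotheses of Theorem \ref{thm:main}. As in \cite[Section 5]{AFW}, cycles for line bundles arise by moving $\tau$ in imaginary directions.

Call $L\in\Lambda$ \emph{compatible} with the degeneration if, for every facet of $P$, it has a lift in $\tM_\bR$ that vanishes on all exponents of $W$ lying over that facet. The vertices of $\Delta$ show that all multiples of $K_X$ are compatible. For the trivial degeneration of a toric manifold, every line bundle is compatible.

Choose an origin to identify $Y_\tau^+$ with $M_\bR$, and put $\ell(\xi)=\max_{v\in P}\langle\xi,v\rangle$. Let $L$ be compatible. We patch its lifts by a partition of unity on the sphere of directions in $M_\bR$. This gives a smooth map $\eta_L$ from $Y_\tau^+$ to the affine space of lifts of $L$, homogeneous of degree zero near infinity. For some $\epsilon>0$, all large $\xi$ and all exponents $v$ of $W$, it satisfies
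\begin{equation}\label{eq:eta}
\langle\xi,v\rangle\ge(1-\epsilon)\ell(\xi)\quad\Longrightarrow\quad\langle\eta_L(\xi),v\rangle=0 .
\end{equation}
Define
\[
F_L=\{\xi-2\pi\ii\,\eta_L(\xi):\xi\in Y_\tau^+\}\subset\tM_\bC .
\]
Its exponential is a cycle in $Y_\tau$. In the toric case, $F_L$ is a smoothing of the conical cycle that the coherent-constructible correspondence \cite{FLTZ} attaches to $L$.

\begin{theorem}
For every compatible $L$, all $\tau\in\Lambda_\bR$ and all $z>0$,
\[
\int_{F_L}e^{-W/z}\,x^{\lambda/z}\,\Omega=Z(L)(\tau-c_1\log z,\ \lambda/z).
\]
\end{theorem}

\begin{proof}
For $0\le\theta\le1$, the cycle $\{\xi-2\pi\ii\,\theta\eta_L(\xi)\}$ lies over $\tau-2\pi\ii\,\theta L$. By \eqref{eq:eta}, each monomial of $W$ on this cycle is either real and positive or $O(e^{(1-\epsilon)\ell(\xi)})$. So $\Re W\ge ce^{\ell(\xi)}$ near infinity. The same bound holds after a small bounded deformation of the cycle.

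Translating the cycle by small complex vectors gives an integral that is holomorphic in the K\"ahler parameter. By Stokes' theorem, these functions agree for nearby $\theta$. They therefore continue the left side of Theorem \ref{thm:main} from $\tau$ to $\tau-2\pi\ii L$. Now apply \eqref{eq:Z}.
\end{proof}

A Fano manifold usually has many Laurent polynomial mirrors, most of which have no relation to the torus action. The theorem carries over to them.

\begin{corollary}\label{cor:any}
Let $X$ be as in Theorem \ref{thm:main}, for instance a spherical Fano manifold, and let $\tau\in\Lambda_\bR$. Let $W'$ be a Laurent polynomial in $n$ variables with positive coefficients, whose Newton polytope $P'$ contains $0$ in its interior. Suppose that $\CT(e^{W'/z})$ is the $H^0(X)$-component of $J_X(\tau,z)$. Then
\[
\int_{\bR^n_{>0}}e^{-W'/z}\,\frac{dx_1\cdots dx_n}{x_1\cdots x_n}
=\frac{n!\vol(P'^\vee)}{(-K_X)^n}\int_X\big(z^{c_1}z^{\deg/2}J_X(\tau,-z)\big)\cup\hG_X .
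\]
In particular, \eqref{eq:main} holds for $W'$ if and only if $n!\vol(P'^\vee)=(-K_X)^n$.
\end{corollary}

\begin{proof}
By Theorem \ref{thm:main}, $\CT(e^{-QW'})=\CT(e^{-QW_\tau})$. By Lemma \ref{lem:laplace}(a), $W'$ and $W_\tau$ have the same minimum value and proportional Gaussian expansions. By Lemma \ref{lem:laplace}(b), their oscillatory integrals are proportional. The constant is found as in \eqref{eq:volume}.
\end{proof}

\appendix
\section{Laplace integrals of positive Laurent polynomials}

Let $W\in\bR[N]$ have positive coefficients, with $0$ in the interior of its Newton polytope. Let $N_W\subset N$ be the lattice generated by its exponents. In logarithmic coordinates on $\bR_{>0}^n$, the function $W$ is proper with positive definite Hessian. So it has a single critical point $x_c$, with value $w_0$.

Let $h=\sum_ah_a(x)Q^a$ be a Laurent polynomial in $Q$, whose coefficients are linear combinations of monomials in $x$ with complex exponents. Its \emph{Gaussian expansion} $\langle h\rangle\in\bC(\!(Q^{-1})\!)$ is defined by
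\[
\int_{\bR_{>0}^n}h\,e^{-QW}\Omega\sim e^{-Qw_0}\Big(\frac{2\pi}Q\Big)^{n/2}\langle h\rangle\qquad(Q\to+\infty).
\]
Each coefficient of $\langle h\rangle$ depends linearly on a finite jet of $h$ at $x_c$.

\begin{lemma}\label{lem:laplace}
\begin{enumerate}
\item[(a)] If the exponents of all $h_a$ lie in $N_W$, then as $Q\to-\infty$,
\[
\CT(he^{-QW})\sim[N:N_W]\;e^{-Qw_0}\,(2\pi|Q|)^{-n/2}\,\langle h\rangle .
\]
\item[(b)] The function $\int_{\bR^n_{>0}}he^{-QW}\Omega$ is determined by $n$, $w_0$ and $\langle h\rangle$, and it depends linearly on $\langle h\rangle$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Compute the constant term as an average over the compact torus through $x_c$. There $\Re W\le w_0$, with equality exactly at the translates of $x_c$ by $\Hom(N/N_W,\bC^*)$. The integrand is invariant under this group, and each translate is a non-degenerate critical point. The saddle point expansion at $x_c$ is given by the same formal Gaussian integral as $\langle h\rangle$.

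(b) Integrating over the level sets of $W$ gives
\[
\int_{\bR^n_{>0}} h_ae^{-QW}\Omega=\int_{w_0}^\infty\omega_a(w)\,e^{-Qw}\,dw .
\]
The function $\omega_a$ has polynomial growth. It is real analytic on $(w_0,\infty)$, because $W$ is a proper submersion over this interval. By the Morse lemma, near $w_0$ it is $(w-w_0)^{n/2-1}$ times a convergent power series.

Multiply $h$ by a power of $Q$ so that all exponents $a$ are non-positive. Replace the factor $Q^a$ by $|a|$-fold integration of $\omega_a$ from $w_0$. The integral becomes the Laplace transform of a single function $\omega$ with the same three properties. By Watson's lemma, $\langle h\rangle$ determines the expansion of $\omega$ at $w_0$ linearly. By analyticity, it determines $\omega$.
\end{proof}

\end{document}
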